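# An O(log log n)-Approximation for Optimum Communication Trees

Claude

*Autonomous unpublished manuscript*

## Abstract

An optimum communication tree connects the points of a finite metric space so as to minimize a demand-weighted sum of tree distances. The best known approximation ratio for this problem is $O(\log n)$, and it comes from probabilistic tree embeddings. This paper addresses the question of whether the logarithmic ratio can be beaten. We give a randomized polynomial-time algorithm with ratio $O(\log\log n)$ for arbitrary metrics and demands. We first prune an optimal tree at every scale, which reduces it to a hierarchy of nearly straight paths. We then show that adequate substitutes for these unknown paths can be read off from maximum flows in the demand graph, and we choose among them by linear programming. As a consequence, every finite metric can be embedded efficiently into a distribution over trees whose expected distortion is within a factor $O(\log\log n)$ of the best possible for that metric.

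## 1 Introduction

Replacing a metric by a tree is a basic step in network design and in the analysis of data. Usually some distances matter more than others, and we want the tree that best preserves them.

In this paper, we study the *optimum communication spanning tree* problem of Hu [12] in metric spaces. We are given an $n$-point metric $(X,d)$ and a demand $w_{uv}\ge0$ for each pair of points. The goal is a spanning tree $T$ on $X$ that minimizes
$$\sum_{\{u,v\}} w_{uv}\,T(u,v),$$
where $T(u,v)$ is the length of the tree path from $u$ to $v$.

The embedding theorem of Fakcharoenphol, Rao and Talwar [10] gives an $O(\log n)$-approximation. That method faces two separate logarithmic barriers. It compares its output with $\sum w_{uv}d(u,v)$, which on graphs of high girth is smaller than the optimum by a factor $\Omega(\log n)$. It also outputs an ultrametric, which on a path costs $\Omega(\log n)$ times the optimum. A better algorithm must be compared with the optimal tree itself, and it must be able to keep long paths intact across many scales.

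One step of our analysis is related to an idea from statistical inference. Kim et al. [15] simplify a cluster tree by fixing a sup-norm tolerance and pruning the branches whose lifetime falls below it. The pruned tree is simpler and is still within the tolerance. We apply a similar operation to the unknown optimal tree, at all tolerances at once. After suitable cuts, pruning at tolerance about $r$ collapses every piece of the tree onto a single path. The cuts can be confined to places where a branch has lived for between $r/\mathrm{polylog}(n)$ and $r$. Each part of the tree therefore pays at only $O(\log\log n)$ scales.

Turning this into an algorithm raises two issues. The first is that the surviving paths may wind through $X$, so that nearby points lie far apart along them. We show that the optimal tree can be straightened at a constant factor in cost. The second is that there are exponentially many straight paths. We show that a path is needed only where the demand graph is expensive to cut. At such a place there is a large flow, and a random path of that flow serves in place of the unknown one.

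**Our contributions:** We give an $O(\log\log n)$-approximation for the metric optimum communication tree problem (Theorem 6). To our knowledge, this is the first $o(\log n)$ ratio for general metrics and demands. We deduce the same ratio for the optimal expected distortion of a probabilistic embedding into trees (Theorem 7). Finally, we show that the factor $\log\log n$ cannot be removed from our structure theorem (Lemma 8).

**Related work:** The communication tree problem is NP-hard even for uniform demands [13, 21], in which case Wu et al. [21] gave an approximation scheme. For general demands, its connection with random trees goes back to Alon et al. [2]. Polylogarithmic ratios were obtained in [4, 5, 19, 21], and the ratio $O(\log n)$ in [10]. If the tree must be a subgraph of a given graph, the construction of [1] gives $O(\log n\log\log n)$. We do not treat that variant.

The work closest to ours is that of Munagala, Sankar and Taylor [18]. They approximate the best probabilistic embedding into *ultrametrics* within a constant factor, using the metric labeling relaxation of Kleinberg and Tardos [16]. See [6] for embeddings with outliers. Our linear program extends their approach from centers to paths. By the path example, ultrametrics alone cannot beat $\log n$ against general trees. Minimizing the *worst-case* distortion of a single tree is a different problem, studied in [3, 7, 9].

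Several other ideas are borrowed. We use heavy paths [20]. Ignoring short pieces of heavy paths in order to obtain a $\log\log n$ loss is a device of Matoušek [17]. Paying for a shortcut with the length it bypasses is familiar from shallow-light trees [14]. The accounting in Appendix C is in the spirit of stopping-time decompositions in geometric measure theory [8].

## 2 Background and Definitions

Throughout, $n\ge16$, the input is rational, and the smallest nonzero distance is $1$. We write $e=uv$ for an unordered pair of distinct points. The *demand graph* is the complete graph on $X$ with capacities $w_e$. All implicit constants are absolute, and we have not optimized them.

**Definition 1.** For a spanning tree $T$ on $X$ whose edges have their $d$-lengths, let $\mathrm{cost}(T)=\sum_e w_eT(e)$. The minimum cost is denoted by $\mathrm{OPT}$.

Clearly $\sum_e w_ed(e)\le\mathrm{OPT}$. We regard a tree as a union of line segments and write $[u,v]$ for the path between two of its points. We use the scales
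$$r_k=1000^k,\qquad R_k=r_{k+1},\qquad 0\le k\le L,$$
where $L\ge1$ is minimal with $r_L\ge\operatorname{diam}X$. The number $L$ is polynomial in the input size.

Our trees are assembled from sets that are parametrized by a height function.

**Definition 2.** A nonempty set $P\subset X$ is a **spine** with base $a\in X$ if the function $f=d(a,\cdot)$ satisfies
$$d(p,q)\le4\,|f(p)-f(q)|\qquad\text{for all }p,q\in P.$$

Every singleton is a spine. If we join the points of a spine in increasing order of $f$, the resulting path has length at most $4d(p,q)$ between any two of its points $p,q$.

**Definition 3.** A **label born at level $j$** is a pair $(P,j)$, where $P$ is a spine with $\operatorname{diam}P\le4R_j$. It is **valid** for $v\in X$ at level $k\le j$ if $d(v,P)\le6R_k$.

A **labeling** assigns to every $v\in X$ and every $0\le k\le L$ a label $\lambda_k(v)$ that is valid for $v$ at level $k$, subject to two rules:

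- $\lambda_L(v)=(\{o\},L)$, where $o\in X$ is a fixed point;
- for $k<L$, either $\lambda_k(v)=\lambda_{k+1}(v)$ or $\lambda_k(v)$ is born at level $k$.

Let $\mathrm{sep}(uv)$ be the largest $r_k$ with $\lambda_k(u)\ne\lambda_k(v)$, or $0$ if there is none. The **cost** of the labeling is $\sum_ew_e\,\mathrm{sep}(e)$.

If only singleton spines are used, a labeling is essentially an ultrametric. A longer spine can be kept through many levels at no cost, as long as it stays within the shrinking tolerance.

We use two published results.

**Steiner point removal** [11]. Given a weighted tree $\tau$ whose vertex set contains $X$, one can compute in polynomial time a weighted tree $\tau'$ with vertex set $X$ such that $\tau\le\tau'\le8\tau$ on pairs of $X$.

**Correlated sampling** [16]. Given distributions $(p_v)_{v\in X}$ on a finite set, one can sample $(Z_v)_{v\in X}$ in expected polynomial time so that $Z_v\sim p_v$ and $\mathbb P(Z_u\ne Z_v)\le\|p_u-p_v\|_1$ for all $u,v$.

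## 3 Labelings

In this section, we show that labelings are a suitable object to optimize. The proofs are in Appendix A.

### 3.1 From labelings to trees

**Lemma 1.** *From any labeling one can compute in polynomial time a spanning tree $T$ on $X$ such that $T(e)=O(d(e)+\mathrm{sep}(e))$ for every pair $e$.*

The term $d(e)$ is paid once, however many levels there are. This is what an ultrametric cannot achieve.

### 3.2 Computing a labeling

**Lemma 2.** *Let $\mathcal P$ be an explicitly listed family of spines that contains the singletons. In expected time polynomial in $|\mathcal P|$ and the input size, one can sample a labeling whose expected cost is at most $6$ times the least cost of a labeling with spines in $\mathcal P$.*

It remains to find a small family $\mathcal P$ that supports a cheap labeling.

## 4 Pruning and Spines

### 4.1 Pruning the optimal tree

The constructions of this subsection are used only in the analysis. Their proofs are in Appendix B.

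Call a path on points of $X$ *straight* if its length between any two of its vertices $u,v$ is at most $1.01\,d(u,v)$.

**Lemma 3.** *There is a rooted spanning tree $T$ with $\mathrm{cost}(T)\le202\,\mathrm{OPT}$ whose edges are partitioned into straight paths directed away from the root, called* branches. *Every path from the root uses edges of at most $D=O(\log^2n)$ branches.*

We fix this tree, take $D\ge2$, and count the root as an additional, trivial branch.

**Definition 4.** A **system of cuts** is a finite set of interior points of edges of $T$, each with a level in $\{0,\dots,L\}$. Given such a system:

- $\ell(uv)$ is the largest $r_k$, $0\le k\le L$, such that $T(u,v)\ge r_k$ or $[u,v]$ contains a cut of level $k$.
- The **trunk** $B_k(v)$ is the branch containing the last cut of level at least $k$ on the path from the root to $v$. If there is no such cut, it is the trivial branch.

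**Lemma 4.** *There is a system of cuts such that*

(i) $\sum_ew_e\ell(e)=O(\log\log n)\cdot\mathrm{OPT}$;

(ii) $T(v,B_k(v))<2r_k$ *for all $v\in X$ and $0\le k\le L$.*

In words, cut the tree at all cuts of level at least $k$. In each piece, everything off the trunk has lifetime less than $2r_k$, so pruning at this tolerance leaves only part of one straight path.

### 4.2 A data-driven family of spines

The algorithm does not know the trunks. It uses the following family $\mathcal P$ instead. We start with all singletons. Then, for each level $k<L$ and each ordered pair $a,a'\in X$ with $R_k/2\le d(a,a')\le3R_k/2$, we do the following.

1. **Compute a flow.** Put
$$U=\{v:d(a,v)\le2R_k\},\quad A=\{v:d(a,v)\le3r_k\},\quad A'=\{v:d(a',v)\le3r_k\}.$$
Find a maximum flow from $A$ to $A'$ in the demand graph induced on $U$. Decompose it into at most $n^2$ simple paths that meet $A\cup A'$ only at their ends.

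2. **Thin each path.** For each path that has interior vertices, greedily choose an inclusion-maximal subset of those vertices that is a spine with base $a$. Add it to $\mathcal P$.

This takes polynomial time. The next theorem, proved in Appendix C, says that replacing the unknown trunks by these spines loses only a constant factor.

**Theorem 5.** *There is a labeling with spines in $\mathcal P$ whose cost is*
$$O\Big(\sum_ew_e\ell(e)\Big)=O(\log\log n)\cdot\mathrm{OPT}.$$

The reason is as follows. Installing a new spine at scale $r$ requires a cut in the demand graph, say of weight $\kappa$, and costs about $r\kappa$. In return there is usually a flow of value about $\kappa$ along the trunk. A flow path can stray from the trunk at a finer scale $r'$ only by using a pair with $\ell(e)\ge r'$. A random flow path therefore tends to remain accurate until such pairs of total weight about $\kappa$ have accumulated, and these pairs pay for its installation.

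We can now state our main result.

**Theorem 6.** *There is a randomized algorithm, running in expected polynomial time, that for every $n$-point metric and all nonnegative demands returns a spanning tree of expected cost $O(\log\log n)\cdot\mathrm{OPT}$.*

**Proof.** Compute $\mathcal P$, sample a labeling by Lemma 2, and convert it to a tree by Lemma 1. By Theorem 5, the expected cost is $O(\sum_ew_ed(e))+O(\log\log n)\cdot\mathrm{OPT}$. The first term is $O(\mathrm{OPT})$. $\Box$

## 5 Applications and Examples

The proofs for this section are in Appendix D.

### 5.1 Probabilistic embeddings

Consider a distribution over weighted trees $\tau$ that contain $X$ and satisfy $\tau\ge d$ on $X$. Its *expected distortion* is $\max_e\mathbb E[\tau(e)]/d(e)$. Let $c^*(X)$ be the infimum over all such distributions.

**Theorem 7.** *In expected polynomial time one can compute a list of spanning trees on $X$ such that, with probability at least $1-n^32^{-n}$, the uniform distribution on the list has expected distortion $O(c^*(X)\log\log n)$.*

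Many algorithms solve a problem on a random dominating tree and lose the expected distortion in their guarantee. They can now lose $O(c^*(X)\log\log n)$, without being told anything about the structure of $X$.

### 5.2 The binary tree

**Lemma 8.** *There are instances with arbitrarily large $n$ on which every labeling, with arbitrary spines, costs $\Omega(\log\log n)\cdot\mathrm{OPT}$.*

The instances are complete binary trees in which the demand splits evenly at each vertex. Thus the bound in Theorem 5 has the right order.

## 6 Discussion

Several questions remain open. First, we do not know whether a constant ratio is possible. Lemma 4 is the only step that loses more than a constant, and Lemma 8 suggests that removing this loss would require spines that branch. Second, our tree may use any pair of points as an edge, and it would be useful to have a similar result for spanning subtrees of a given graph. Finally, our constants and our linear program are large, and a combinatorial algorithm would be preferable.

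## A Proofs for Section 3

### A.1 Proof of Lemma 1

**Proof.** A *cluster of level $k$* is a maximal set of points that agree on $\lambda_k,\dots,\lambda_L$. Going down from level $L$, we give each cluster a path. If its label $(P,k)$ is born at level $k$, it receives a fresh copy of the path through $P$. Otherwise it shares the path of its parent cluster. Let $\pi_k(v)$ be the vertex nearest to $v$ in $d$ on the path of its level-$k$ cluster, with ties broken in a fixed way.

For each cluster of level $k<L$ with a fresh path, choose a member $z$ and join $\pi_k(z)$ to $\pi_{k+1}(z)$. Finally, attach each $v\in X$ as a leaf to $\pi_0(v)$. Every vertex of the resulting tree $\tau$ is a copy of a point of $X$, and we give every edge its $d$-length. Hence $\tau\ge d$ on $X$.

We claim that $\tau(\pi_k(v),\pi_{k+1}(v))=O(r_k)$. If the label of $v$ does not change at level $k$, the two vertices coincide. Otherwise, let $z$ be the chosen member of its cluster, so that $d(v,z)\le16R_k$. The four vertices
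$$\pi_k(v),\quad\pi_k(z),\quad\pi_{k+1}(z),\quad\pi_{k+1}(v)$$
are all within $d$-distance $O(r_k)$ of $v$. Consecutive ones are adjacent or lie on a common spine path. This proves the claim, and summing gives $\tau(v,\pi_k(v))=O(r_k)$.

Given $u\ne v$, let $k$ be the smallest level at which they share a cluster. Then $r_k\le1000\max\{1,\mathrm{sep}(uv)\}$, and
$$\tau(u,v)\le O(r_k)+4\big(d(u,v)+12R_k\big)=O\big(d(u,v)+\mathrm{sep}(uv)\big).$$
Apply Steiner point removal, and then reset each edge to its $d$-length. Since $\tau'\ge\tau\ge d$, the last step increases no distance. $\Box$

### A.2 Proof of Lemma 2

**Proof.** The admissible sequences $\lambda_L(v),\dots,\lambda_0(v)$ of a point $v$ are the paths through a layered graph of polynomial size. Let $x_v$ be a unit flow through this graph, and let $x_v^k(\mu,\lambda)$ be its value on the transition from $\lambda_{k+1}=\mu$ to $\lambda_k=\lambda$. Inadmissible transitions have value zero. We solve the linear program
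$$\text{minimize}\quad\sum_{uv}w_{uv}\sum_{k<L}r_k\,\|x_u^k-x_v^k\|_1 .$$
For an integral labeling, $\|x_u^k-x_v^k\|_1\le2$, and this norm vanishes when $r_k>\mathrm{sep}(uv)$. Hence the optimum is at most $3$ times the least cost of a labeling.

We round from the top down. For each level $k$ and label $\mu$, apply correlated sampling, with fresh randomness, to the points with $\lambda_{k+1}(v)=\mu$. The distribution of $v$ is $y_v/m_v$, where $y_v=x_v^k(\mu,\cdot)$ and $m_v=\|y_v\|_1$. By induction and flow conservation, $\mathbb P(\lambda_{k+1}(v)=\mu)=m_v$.

Suppose $0<m_u\le m_v$. The probability that $u$ and $v$ both hold $\mu$ at level $k+1$ and disagree at level $k$ is at most
$$m_u\Big\|\frac{y_u}{m_u}-\frac{y_v}{m_v}\Big\|_1\le\|y_u-y_v\|_1+(m_v-m_u)\le2\|y_u-y_v\|_1 .$$
Summing over $\mu$ gives $\mathbb P(\mathrm{sep}(uv)=r_k)\le2\|x_u^k-x_v^k\|_1$, and the lemma follows. $\Box$

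## B Proofs for Section 4.1

### B.1 Proof of Lemma 3

**Proof.** The *load* of a tree edge is the total demand routed through it. The cost of an edge is its load times its length, and these costs sum to the cost of the tree.

Start with an optimal tree. By heavy path decomposition, partition its edges into paths so that every tree path uses $O(\log n)$ of them. All edges are initially *active*, and some will later be *frozen*.

We process each path $H$ of the partition recursively. The result is a tree on the vertices of $H$ whose active edges form a straight path between the ends of $H$. A single edge needs no processing. Otherwise, split $H$ at a middle vertex $m$ and process the two halves. Let $Q$ be the concatenation of their active paths.

If $Q$ is straight, we are done. If not, choose an inclusion-maximal subpath $Q[u,v]$ of length greater than $1.01\,d(u,v)$. Its ends lie on opposite sides of $m$. Add the active edge $uv$, delete an edge of $Q[u,v]$ of minimum load $\phi$, and freeze the rest of $Q[u,v]$. After splitting at $m$, the newly frozen edges form at most three straight paths.

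The new active path is straight. Pairs on the same side are unaffected, and $u,v$ are now adjacent. Any other pair on opposite sides satisfied the bound by maximality, and its path has become shorter.

Let $\Gamma$ be the cost of the edges of $Q[u,v]$ before the exchange, so that $\Gamma\ge\phi\cdot\mathrm{length}(Q[u,v])$. Loads outside the cycle do not change. Each newly frozen edge gains load at most $\phi$, so the frozen cost rises by at most $2\Gamma$. The new edge has load $\phi$ and cost at most $\Gamma/1.01$, so the active cost falls by at least $\Gamma/101$. Therefore
$$202\cdot(\text{active cost})+(\text{frozen cost})$$
never increases, and the final tree costs at most $202\,\mathrm{OPT}$.

The frozen paths and the final active paths partition its edges into straight paths. The recursion has depth $O(\log n)$, and each level adds at most three frozen paths to the route from a vertex to the current active path. Hence any two vertices of $H$ are joined using $O(\log n)$ straight paths, and any two points of $X$ using $O(\log^2n)$. Root the tree anywhere, and split each straight path at its vertex nearest to the root. $\Box$

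### B.2 Proof of Lemma 4

**Proof.** For an interior point $q$ of an edge, let $\mathrm{age}(q)$ be its tree distance from the start of its branch. Put
$$Z_k=\{q:r_k/D\le\mathrm{age}(q)\le r_k\},\qquad\Phi_k(q)=\frac{\mathrm{length}(Z_k\cap[\mathrm{root},q])}{r_k}.$$
Choose independent uniform $\theta_k\in[0,1/4)$. The cuts of level $k$ are the points with $\Phi_k(q)\in\theta_k+\frac14\mathbb Z$. Almost surely there are finitely many cuts, none is a vertex, and none has two levels.

(i) The expected number of cuts of level $k$ on $[u,v]$ is $(4/r_k)\,\mathrm{length}(Z_k\cap[u,v])$. Each point lies in at most $1+\log_{1000}D$ of the sets $Z_k$. Hence
$$\mathbb E\,\ell(uv)\le T(u,v)+4(1+\log_{1000}D)\,T(u,v).$$
Multiply by $w_{uv}$, sum, and fix an outcome for which the sum is at most its mean.

(ii) Let $p$ be the last point of $B_k(v)$ on the path from the root to $v$. Then $[p,v]$ contains no cut of level $k$. It consists of at most $D$ pieces, each an initial segment of a branch.

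Suppose $T(p,v)\ge2r_k$. If some piece has length at least $r_k$, then $\Phi_k$ increases along it by $1-1/D\ge1/2$. Otherwise, $\Phi_k$ increases along $[p,v]$ by at least $(2r_k-D\cdot r_k/D)/r_k=1$. In both cases $[p,v]$ contains a cut of level $k$, a contradiction. $\Box$

## C Proof of Theorem 5

### C.1 Coordinates along a branch

Fix the cuts of Lemma 4 and put $\Lambda=\sum_ew_e\ell(e)$. Let $G_k$ be the subgraph of the demand graph formed by the pairs with $\ell(e)<r_k$. If $uv\in G_k$, then $T(u,v)<r_k$ and $[u,v]$ contains no cut of level at least $k$.

Fix a branch $B$. The following notation depends on $B$. The *projection* of $v\in X$ is the vertex of $B$ nearest to $v$ in $T$. Let $h(v)$ be the tree distance from the start of $B$ to this projection, and put $\delta(v)=T(v,B)$. Let
$$V_k=\{v:B_k(v)=B\},\qquad H_k=G_k[V_k].$$
We use four facts.

**(F1)** An edge $uv$ of $G_k$ with one end in $V_k$ has both ends in $V_k$, and $|h(u)-h(v)|<r_k$. On $V_k$ we have $\delta<2r_k$. The graph $H_0$ has no edges.

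**(F2)** For all $u,v\in X$,
$$\frac{|h(u)-h(v)|}{1.01}-\delta(u)-\delta(v)\le d(u,v)\le|h(u)-h(v)|+\delta(u)+\delta(v).$$

**(F3)** If $v\in V_{k+1}\setminus V_k$, then a cut of level $k$ lies between $v$ and its projection.

**(F4)** If $v\in V_k$, $k<L$ and $h(v)\ge2r_{k+1}$, then $v\in V_{k+1}$.

Facts (F1) and (F3) follow from Definition 4 and Lemma 4(ii), and (F2) follows from straightness. If (F4) failed, the root path of $v$ would leave $B_{k+1}(v)$ no later than the start of $B$. Then $T(v,B_{k+1}(v))\ge h(v)$, contrary to Lemma 4(ii).

The *span* of an edge $uv$ is the closed interval between $h(u)$ and $h(v)$. For $s<s'$, a path *crosses* $I=[s,s']$ if it runs from $\{h\le s\}$ to $\{h\ge s'\}$. In a minimal crossing subpath, the span of every edge meets $I$.

Let $\kappa_k(I)$ be the maximum value of a flow in $H_k$ along paths that cross $I$. It can only decrease when $I$ is enlarged. By max-flow min-cut, there is a set $Y_k(I)\subset V_k$ that contains $V_k\cap\{h\le s\}$, avoids $\{h\ge s'\}$, and has boundary of weight $\kappa_k(I)$ in $H_k$.

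For $t\in\mathbb R$, put $N_j(t)=[t-40R_j,t+40R_j]$. For $j<L$, let $E_j(t)$ be the set of edges of $H_{j+1}$ with $\ell(e)=r_j$ whose span meets $N_j(t)$. Write
$$\beta_j(t)=w(E_j(t)),\qquad\beta(t)=\sum_j\beta_j(t).$$
A pair $e$ contributes for at most one branch and one level $j$, and then on a set of $t$ of length at most $81R_j=81000\,\ell(e)$. Therefore
$$\sum_B\int\beta(t)\,dt=O(\Lambda).\tag{1}$$

**Lemma 9.** *Let $0\le i\le k\le L$ and $t\in\mathbb R$.*

(i) *Let $\gamma$ be a path in $H_k$ on which $h$ is not constant, and suppose that $\gamma$ avoids $E_j(t)$ for all $i\le j<k$. Then for each $i\le j\le k$, every edge of $\gamma$ whose span meets $N_j(t)$ belongs to $H_j$.*

(ii) *If $I,I'$ are nondegenerate closed intervals with $I'\subset I\cap N_i(t)$, then*
$$\kappa_k(I)\le\kappa_i(I')+\sum_{i\le j<k}\beta_j(t).$$
*In particular, $\kappa_k(I)\le\sum_{j<k}\beta_j(t)$ for every $t$ in the interior of $I$.*

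**Proof.** (i) We use downward induction on $j$, the case $j=k$ being the hypothesis. Call an edge of $\gamma$ *near* if its span meets $N_j(t)$. By induction every near edge lies in $H_{j+1}$. It is not in $E_j(t)$, so it lies in $G_j$.

Suppose that an end $v$ of a near edge is outside $V_j$. By (F3), a cut $q$ of level $j$ separates $v$ from $B$. The near edge lies in $G_j$, so both of its ends are beyond $q$, and its span is the single point $h(v)\in N_j(t)$. All points beyond $q$ have this same value of $h$. Since $h$ is not constant on $\gamma$, some edge of $\gamma$ has exactly one end beyond $q$. That edge is near and is not in $G_j$, a contradiction.

(ii) Take a maximum flow across $I$ and discard the paths that meet some $E_j(t)$ with $i\le j<k$. The value lost is at most $\sum_{i\le j<k}\beta_j(t)$. By (i), each remaining path has a subpath in $H_i$ that crosses $I'$. For the last assertion, take $i=0$ and a short interval $I'$ around $t$. $\Box$

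### C.2 Cells and windows

For $0\le k<L$, the *cells* of level $k$ are the intervals $[mR_k,(m+1)R_k)$, and the *windows* of level $k$ are the intervals $[mR_k/10,(m+1)R_k/10]$, where $m\in\mathbb Z$. For an interval $I$, let $cI$ be the closed concentric interval of length $c|I|$. In sums over cells or windows, $k$ denotes the level.

Let $W_J^-$ and $W_J^+$ be the windows just outside a cell $J$, on its left and on its right. Put
$$S_J=Y_k(W_J^+)\setminus Y_k(W_J^-).$$
This set contains every $v\in V_k$ with $h(v)\in J$, and every $v\in S_J$ has $h(v)$ within $R_k/10$ of $J$. Its boundary in $H_k$ has weight at most $\kappa_k(W_J^-)+\kappa_k(W_J^+)$.

Write $\kappa(J)=\kappa_k(3J)$. Call a window $W$ *exposed* if $\kappa_k(W)>4\kappa_k(60W)$. Since $3J\subset60W_J^\pm$,
$$\kappa_k(W_J^\pm)\le4\kappa(J)\quad\text{unless }W_J^\pm\text{ is exposed}.\tag{2}$$

**Lemma 10.** *We have $\sum_{W\text{ exposed}}|W|\,\kappa_k(W)\le4\int\beta(t)\,dt$.*

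**Proof.** Fix $t$. Let $W_1,\dots,W_m$ be the exposed windows whose middle third contains $t$, with levels $k_1>\dots>k_m$. Then
$$60W_{i+1}\subset[t-4R_{k_{i+1}},\,t+4R_{k_{i+1}}]\subset W_i\cap N_{k_{i+1}}(t).$$
Lemma 9(ii) and the definition of an exposed window give
$$\kappa_{k_i}(W_i)\le\tfrac14\kappa_{k_{i+1}}(W_{i+1})+\sum_{k_{i+1}\le j<k_i}\beta_j(t)\qquad(i<m),$$
and also $\kappa_{k_m}(W_m)\le\sum_{j<k_m}\beta_j(t)$. Adding these inequalities yields $\sum_i\kappa_{k_i}(W_i)\le\frac43\beta(t)$. Now integrate over $t$. $\Box$

Let $\partial(J)$ be the total weight of the pairs outside $G_k$ that have an end $v\in V_k$ with $h(v)\in7J$. A pair $e$ is counted only at levels with $r_k\le\ell(e)$. At each such level it is counted for $O(1)$ cells in total over all branches. Hence
$$\sum_B\sum_J|J|\,\partial(J)=O(\Lambda).\tag{3}$$
Call $J$ *strong* if $\kappa(J)>2\partial(J)$.

### C.3 The spine of a strong cell

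**Lemma 11.** *Let $J$ be a strong cell of level $k$. There are a random spine $P_J\in\mathcal P$ and a deterministic subset $\Omega_J$ of the middle third of $J$, of measure at least $|J|/6$, with the following properties.*

(i) *$(P_J,k)$ is a label that is valid at level $k$ for every $v\in S_J$.*

(ii) *For each $t\in\Omega_J$ and $0\le m<k$, with probability at least $1-2\sum_{m<j<k}\beta_j(t)/\kappa(J)$,*
$$d(v,P_J)\le6R_i\quad\text{whenever }m<i<k,\ v\in V_i,\ |h(v)-t|\le2R_i.\tag{4}$$

**Proof.** First, we find suitable paths in one of the flows computed in Section 4.2. Since $\kappa(J)>0$, some path in $H_k$ crosses $3J$. By (F1), projecting its vertices gives vertices $a,a'$ of $B$ such that $h(a)$ and $h(a')$ are within $r_k$ of the left and right ends of $J$. By (F2), the triple $(k,a,a')$ is one of those considered in Section 4.2. Let $U,A,A'$ be its sets. Facts (F1) and (F2) give, for $v\in V_k$,
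$$|h(v)-h(a)|<r_k\ \Longrightarrow\ v\in A\ \Longrightarrow\ |h(v)-h(a)|\le6r_k,\tag{5}$$
and likewise for $a'$ and $A'$. They also show that $h(v)\in7J$ for all $v\in V_k\cap U$.

Every path in $H_k$ that crosses $3J$ has a minimal subpath that crosses $[h(a),h(a')]$. This subpath runs from $A$ to $A'$ and stays in $U$. So $H_k[V_k\cap U]$ carries a flow of value $\kappa(J)$ from $A$ to $A'$.

The paths of the computed maximum flow are of three kinds: those contained in $H_k$, those vertex-disjoint from $V_k$, and the rest. Paths of the second kind can be combined with the flow just found. By maximality, the first and third kinds therefore have total value at least $\kappa(J)$. By (F1), each path of the third kind uses a pair counted in $\partial(J)$. Hence the first kind has total value at least $\kappa(J)/2$.

Choose a path $\gamma$ of the first kind with probability proportional to its value. Then
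$$\mathbb P(e\in\gamma)\le2w_e/\kappa(J)\quad\text{for every pair }e.\tag{6}$$
The interior vertices of $\gamma$ avoid $A\cup A'$, and each step changes $h$ by less than $r_k$. By (5), interior vertices exist and all satisfy $h(a)<h<h(a')$. Let $P_J$ be the spine obtained from $\gamma$. Since $P_J\subset U$, its diameter is at most $4R_k$. Every $v\in S_J$ has $d(v,a)\le2R_k$, and this proves (i).

Second, we define $\Omega_J$. Let $f=d(a,\cdot)$. On $[h(a),h(a')]$, let $\tilde f$ be the piecewise linear function with $\tilde f(h(p))=f(p)$ at the vertices $p$ of $B$. It is $1$-Lipschitz, so $g(s)=s-\tilde f(s)$ is nondecreasing. By straightness, the total increase of $g$ is at most $(R_k+2r_k)/101<R_k/100$.

Consider the nondegenerate intervals $I$ on which $g$ increases by more than $|I|/4$. By the one-dimensional maximal inequality, their union has measure at most $12R_k/100$. Let $\Omega_J$ be the middle third of $J$ with this union removed. Its measure is at least $|J|/6$, and
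$$|\tilde f(s)-\tilde f(t)|\ge\tfrac34|s-t|\quad\text{for all }t\in\Omega_J,\ s\in[h(a),h(a')].\tag{7}$$

Finally, we prove (ii). Fix $t\in\Omega_J$. By (6), with the stated probability $\gamma$ avoids $E_j(t)$ for all $m<j<k$. Assume this, and fix $m<i<k$. Applying Lemma 9(i) to an edge whose span contains $t$, we obtain an interior vertex $x$ of $\gamma$ with
$$|h(x)-t|<r_i,\qquad\delta(x)<2r_i.$$

Let $u$ be any interior vertex of $\gamma$, and put $s=|h(u)-t|$. Let $j\in[i,k]$ be minimal with $s\le40R_j$. Lemma 9(i) gives $\delta(u)<2r_j$. If $j>i$, then $s>40R_{j-1}=40r_j$. In either case,
$$\delta(u)\le2r_i+s/20 .$$
Using (F2) and (7), we obtain
$$d(u,x)\le1.05\,s+5r_i,\qquad|f(u)-f(x)|\ge0.7\,s-5r_i .$$
Consequently, $d(u,x)>4|f(u)-f(x)|$ implies $s<100r_i/7$, and then $d(u,x)\le20r_i$.

By maximality of $P_J$, either $x\in P_J$ or some $u\in P_J$ satisfies $d(u,x)>4|f(u)-f(x)|$. Thus $d(x,P_J)\le20r_i$. Every $v$ as in (4) therefore has $d(v,P_J)\le2R_i+25r_i\le6R_i$. $\Box$

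### C.4 The labeling and its cost

Draw the spines of Lemma 11 independently for all strong cells of all branches. For every other cell $J$ that contains $h(x)$ for some $x\in V_k$, fix such an $x$ and put $P_J=\{x\}$. By (F2), this label is also valid for all of $S_J$.

We construct $\lambda_k$ for $k=L-1,\dots,0$, treating each branch separately. Recall that the sets $V_k$ of the different branches partition $X$.

Call a cell $J$ of level $k$ *stale* if some $v\in V_k$ with $h(v)\in J$ has a label $\lambda_{k+1}(v)$ that is not valid for $v$ at level $k$. If $v\in V_k$ belongs to $S_J$ for some stale $J$, choose the leftmost such cell and set $\lambda_k(v)=(P_J,k)$. Otherwise, set $\lambda_k(v)=\lambda_{k+1}(v)$. Every invalid label is replaced, so the result is a labeling with spines in $\mathcal P$.

**Lemma 12.** *For each branch,*
$$\mathbb E\sum_{J\text{ strong and stale}}|J|\,\kappa(J)\le48\int\beta(t)\,dt .$$

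**Proof.** Fix $t$. There is at most one cell containing $t$ at each level. Call it *eligible* if it is strong and $t\in\Omega_J$.

Let $J$ be an eligible cell of level $k$. Let $m=m(J)<k$ be the largest index with
$$\sum_{m\le j<k}\beta_j(t)\ge\kappa(J)/4.\tag{8}$$
Such an index exists by Lemma 9(ii). Call $J$ *successful* if it is stale and (4) holds for this $t$ and $m$.

Whether $J$ is stale depends only on spines of levels above $k$, so it is independent of $P_J$. By maximality of $m$, we have $\sum_{m<j<k}\beta_j(t)<\kappa(J)/4$. Lemma 11(ii) then gives
$$\mathbb P(J\text{ is successful})\ge\tfrac12\,\mathbb P(J\text{ is stale}).\tag{9}$$

We claim that if $J$ is successful, then no cell containing $t$ is stale at any level $j$ with $m<j<k$. To see this, we prove by downward induction that, for $m<j\le k$,
$$\lambda_j(v)=(P_J,k)\quad\text{for all }v\in V_j\text{ with }|h(v)-t|\le R_j/5.\tag{10}$$

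For $j=k$, such a value $h(v)$ lies in $J$ at distance at least $R_k/3-R_k/5>R_k/10$ from its ends. So $v$ belongs to $S_J$ and to no other set $S_{J'}$ of that level.

Now let $m<j<k$, and let $v\in V_j$ satisfy $|h(v)-t|\le2R_j$. Since $J$ is stale and $h\ge0$, we have $J\subset[0,\infty)$ and $t\ge R_k/3$. Hence $h(v)\ge2r_{j+1}$, and $v\in V_{j+1}$ by (F4). Since $2R_j\le R_{j+1}/5$, the induction hypothesis gives $\lambda_{j+1}(v)=(P_J,k)$. By (4), this label is valid for $v$ at level $j$.

Therefore no level-$j$ cell contained in $[t-2R_j,t+2R_j]$ is stale. These cells include the one containing $t$, and every $J'$ whose set $S_{J'}$ contains a point with $|h(v)-t|\le R_j/5$. This proves (10) and the claim.

By the claim, the index ranges $[m(J),k)$ of the successful cells are disjoint. From (8),
$$\sum_{J\text{ successful}}\kappa(J)\le4\beta(t).$$
By (9), the expected sum of $\kappa(J)$ over the eligible stale cells is at most $8\beta(t)$. Integrate over $t$ and use $|\Omega_J|\ge|J|/6$. $\Box$

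**Proof of Theorem 5.** Suppose that $\mathrm{sep}(uv)=r_k>\ell(uv)$. Then $uv$ is an edge of $H_k$ for some branch, and $\lambda_{k+1}(u)=\lambda_{k+1}(v)$. Since their labels differ at level $k$, some stale cell $J$ has exactly one of $u,v$ in $S_J$. Therefore
$$\sum_ew_e\,\mathrm{sep}(e)\le\Lambda+\sum_B\sum_{J\text{ stale}}r_k\big(\kappa_k(W_J^-)+\kappa_k(W_J^+)\big).$$
Each window occurs as $W_J^\pm$ for at most one cell. By (2) and the definition of a strong cell, the contribution of a branch is at most
$$\sum_{W\text{ exposed}}|W|\,\kappa_k(W)\;+\;16\sum_J|J|\,\partial(J)\;+\;8\sum_{J\text{ strong and stale}}|J|\,\kappa(J).$$
By Lemmas 10 and 12, together with (1) and (3), the expected cost of the labeling is $O(\Lambda)$. Some outcome costs no more than the expectation, and $\Lambda=O(\log\log n)\cdot\mathrm{OPT}$ by Lemma 4(i). $\Box$

## D Proofs for Section 5

### D.1 Proof of Theorem 7

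**Proof.** We use multiplicative weights, as in [5]. Let $m=\binom n2$, and start with $y_e=1$ for every pair. In each round, put
$$p_e=\frac{y_e}{\sum_{e'}y_{e'}},\qquad w_e=\frac{p_e+1/m}{d(e)}.$$
Averaging and Steiner point removal show that $\mathrm{OPT}\le16c^*(X)$ for these demands.

Run the algorithm of Theorem 6 independently $n$ times and keep the cheapest tree $T$. Let $\Gamma$ be at least a sufficiently large constant times $c^*(X)\log\log n$. By Markov's inequality, $\mathrm{cost}(T)\le\Gamma$ with probability at least $1-2^{-n}$. In that event, the stretches $s_e=T(e)/d(e)$ satisfy
$$\sum_ep_es_e\le\Gamma,\qquad s_e\le m\Gamma .$$
Multiply each $y_e$ by $1+s_e/(m\Gamma)$.

Perform $N=\lceil m\ln m\rceil\le n^3$ rounds. If all succeed, then $\sum_ey_e\le m\exp(N/m)$. Since $1+z\ge2^z$ on $[0,1]$, the average stretch of each pair is at most
$$\frac{m\Gamma}{N\ln2}\Big(\ln m+\frac Nm\Big)\le3\Gamma .$$
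A minimum spanning tree shows that $c^*(X)\le n$. We may therefore try $O(\log n)$ powers of two for $\Gamma$ and return the list of least expected distortion. $\Box$

### D.2 Proof of Lemma 8

**Proof.** Let $X$ be the complete binary tree of depth $H$ with unit edges. Let $w_e$ be the probability that a uniformly random root-to-leaf path uses $e$ as an edge. Then $\mathrm{OPT}=H$ and $n=2^{H+1}-1$.

Fix a labeling, a level $k$, and a vertex $v$ with at least $100R_k$ generations below it. Let $P$ be the spine of $\lambda_k(v)$, with height function $f$. Consider the descendants $u$ of $v$ at distance $100R_k$ with $\lambda_k(u)=\lambda_k(v)$. Each is within $6R_k$ of a point of $P$. These points of $P$ are within $106R_k$ of $v$, so their $f$-values lie in an interval of length $212R_k$.

If two such descendants have different ancestors $50R_k$ generations below $v$, their points on $P$ are at distance at least $88R_k$. Their $f$-values then differ by at least $22R_k$. So at most $10$ of the $2^{50R_k}$ possible ancestors occur.

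Hence a random downward path of length $100R_k$ from $v$ contains an edge with $\mathrm{sep}\ge r_k$ with probability at least $1/2$. Dividing the root-to-leaf path into such blocks gives
$$\sum_ew_e\,\mathrm{sep}(e)\ \ge\ \frac12\sum_kr_k\,w\big(\{e:\mathrm{sep}(e)\ge r_k\}\big)\ \ge\ \frac14\sum_kr_k\Big\lfloor\frac{H}{100R_k}\Big\rfloor=\Omega(H\log H).$$
Since $H=\Theta(\log n)$, the lemma follows. $\Box$
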